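\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nup}{\overline{N}}
\newcommand{\Nlo}{\underline{N}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Nielsen realization and smoothing\\ for Anosov flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an Anosov flow on a closed $3$-manifold, we prove that every finite group of classes of self orbit equivalences is realized by diffeomorphisms that preserve, up to sign, the generator of an orbit equivalent smooth Anosov flow. The flow need not be transitive and may be merely topologically Anosov. In particular, Shannon's theorem on smooth models of topological Anosov flows holds equivariantly and without transitivity. The main step is the construction of a $C^1$ structure on the orbit space that is fixed by the given group.
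\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a closed hyperbolic surface and $\phi$ be its geodesic flow. A mapping class of $S$ acts on the circle at infinity, and so induces a homeomorphism of the unit tangent bundle that permutes the orbits of $\phi$ \cite{Gro}. This homeomorphism is defined only up to sliding points along orbits, and it usually preserves neither the smooth structure nor the time parameter. For a finite group of mapping classes, these defects can be removed. By Kerckhoff's solution of the Nielsen realization problem \cite{Ker}, the group acts by isometries of some other hyperbolic metric. It therefore acts by diffeomorphisms commuting with a flow that is orbit equivalent to $\phi$.

The same question makes sense for every Anosov flow. Throughout, $M$ is a closed connected $3$-manifold, not necessarily orientable, and $\phi$ is a topological Anosov flow on $M$. The definition is recalled in Section~\ref{subsec:prelim} and includes all smooth Anosov flows. A \emph{self orbit equivalence} is a homeomorphism $g$ of $M$ sending orbits onto orbits. We put $\sgn(g)=1$ if $g$ preserves the direction of the flow and $\sgn(g)=-1$ if $g$ reverses it. A \emph{time shift} is a self orbit equivalence of the form $x\mapsto\phi^{\tau(x)}(x)$ with $\tau$ continuous. The analogue of the mapping class group is
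$$
    \Sym(\phi)=\{\text{self orbit equivalences}\}/\{\text{time shifts}\}.
$$
Our main result solves the realization problem for this group.

\begin{thm}
\label{main:nielsen}
Let $G\subseteq\Sym(\phi)$ be a finite subgroup. Then there exist a smooth structure on $M$, a $C^\infty$ Anosov vector field $Y$, a $C^\infty$ action of $G$ on $M$, and a direction-preserving orbit equivalence $h$ from $\phi$ to the flow of $Y$, homotopic to the identity, such that for every $g\in G$,
$$
    g_*Y=\sgn(g)Y
    \qquad\text{and}\qquad
    h^{-1}\circ g\circ h\ \text{ represents the class }g.
$$
\end{thm}

A $3$-manifold has a unique smooth structure up to diffeomorphism, so the freedom to choose one is only a convenience. To prove the theorem, we first lift $G$ to a group of homeomorphisms by an averaging argument. Most of the work lies in smoothing the flow and the action simultaneously.

\begin{thm}
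\label{main:smoothing}
Let $G$ be a finite group of self orbit equivalences of $\phi$. Then there exist a smooth structure on $M$ in which $G$ acts smoothly, a $C^\infty$ Anosov vector field $Y$ with $g_*Y=\sgn(g)Y$ for all $g\in G$, and a $G$-equivariant direction-preserving orbit equivalence from $\phi$ to the flow of $Y$ that is homotopic to the identity.
\end{thm}

\subsection{Realization and smoothing problems}

For the trivial group, Theorem~\ref{main:smoothing} concerns the following question; see \cite{Sha,BM} for background.
\begin{center}
    \it Is every topological Anosov flow orbit equivalent to a smooth Anosov flow?
\end{center}
Shannon \cite{Sha} answered it for transitive flows, and Agol--Tsang \cite{AT} treated transitive pseudo-Anosov flows. Both proofs start from a Birkhoff section, which exists only in the transitive case. Our argument does not use one.

\begin{cor}
\label{cor:smoothing}
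Every topological Anosov flow on a closed $3$-manifold, transitive or not, is orbit equivalent to a $C^\infty$ Anosov flow.
\end{cor}

To our knowledge, Theorem~\ref{main:nielsen} is new even for smooth transitive flows, and Corollary~\ref{cor:smoothing} is new for non-transitive flows. We claim little novelty for the realization by homeomorphisms in Proposition~\ref{prop:top}. It is close to Gromov's construction \cite{Gro} and to the reconstructions of a flow from its orbit space or ideal circle in \cite{BFM,BWZ}. Flows with singular orbits are not treated here.

\subsection{Invariant differentiable structures on orbit spaces}

Cawley \cite{Caw} parametrized the differentiable structures of an Anosov map of the $2$-torus by pairs of potentials, using the associated measures on leaves as coordinates. Asaoka \cite{Asa} used the same principle to make transitive codimension-one Anosov flows preserve volume. From this point of view, a structure fixed by $G$ should come from a potential fixed by $G$.

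There are two difficulties. First, a topological flow has no given H\"older structure. We construct potentials satisfying a condition of Walters \cite{Wal} by means of Frink's metrization lemma, as Fried \cite{Fri} and Fathi \cite{Fat} used that lemma for expansive homeomorphisms. Second, for a non-transitive flow the measure attached to a potential may be zero or infinite on open sets. We normalize the potential separately on each attractor and make it large elsewhere. The resulting invariant $C^1$ structure on the orbit space is described in Theorem~\ref{thm:C1}.

The measures are versions of the Margulis measures \cite{Mar}. We define them by coverings, following Hamenst\"adt \cite{Ham}, Hasselblatt \cite{Has} and Climenhaga--Pesin--Zelerowicz \cite{CPZ}, and estimate them by Bowen's counting method \cite{Bow}.

\subsection*{Organization of the paper}

Section~\ref{sec:top} collects facts about orbit spaces and realizes finite subgroups of $\Sym(\phi)$ by homeomorphisms. Section~\ref{sec:potentials} constructs the potentials. Section~\ref{sec:measures} defines the measures on unstable leaves and selects a potential for which they are locally finite and have full support. Section~\ref{sec:smooth} turns these measures into coordinates and proves the main theorems.

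\section{Topological Anosov flows and their symmetries}
\label{sec:top}

This section lists the properties of $\phi$ that we use, and solves the realization problem in the topological category.

\subsection{Preliminaries on orbit spaces}
\label{subsec:prelim}

An expansive flow without fixed points on a closed $3$-manifold has weak stable and unstable foliations, possibly with singular orbits \cite{IM,Pat}. The flow is \emph{topologically Anosov} if there are no singular orbits.

Let $X$ be the universal cover of $M$, with deck group $\pi$ and a proper $\pi$-invariant metric $d$. We write $\phi$ also for the lifted flow and $p\colon X\to P$ for the projection to its orbit space. A point $q\in P$ is regarded as a subset of $X$, so that $d(x,q)$ makes sense. We use only the following standard facts; see \cite{IM,Pat,FM,BM}.

\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The action of $\bR$ on $X$ is free and proper, and $P$ is a plane. In particular, there is a continuous function $\theta\colon X\to\bR$ with $\theta(\phi^tx)=\theta(x)+t$.
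\item\label{A2} The weak foliations descend to two topologically transverse foliations of $P$. Their leaves are properly embedded lines, and a stable leaf meets an unstable leaf at most once.
\item\label{A3} There is $\eps_0>0$ such that for every $\delta>0$ there is $T$ with the following property. If $d(x,q)\leq\eps_0$ and $q$ lies in the stable leaf of $p(x)$, then $d(\phi^tx,q)<\delta$ for all $t\geq T$. The same holds for unstable leaves and $t\leq-T$.
\end{enumerate}

The uniformity in \ref{A3} comes from expansiveness. Indeed, small plaques lie in local stable sets, so $q$ stays close to $\phi^tx$ for $t\geq0$. If the convergence were not uniform, translating by $\pi$ and passing to a limit would give two distinct orbits that stay close for all time. By compactness of $M$, these properties do not depend on $d$ or on the time parameter.

Let $W^u(x)\subseteq X$ be the weak unstable leaf of $x$. We write $[q,q']$ for the intersection of the stable leaf of $q$ with the unstable leaf of $q'$, when it exists.

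\begin{lemma}
\label{lem:uniform}
For every $\delta>0$ there is $\eta>0$ such that the following hold for all $x\in X$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $q$ and $q'$ pass within $\eta$ of $x$, then $[q,q']$ exists and passes within $\delta$ of $x$.
\item If $q\subseteq W^u(x)$ passes within $\eta$ of $x$, then every orbit between $p(x)$ and $q$ in this leaf passes within $\delta$ of $x$.
\item If $d(x,\phi^tx)<\eta$, then $|t|<\delta$.
\end{enumerate}
Moreover, an upper bound for $d(x,\phi^tx)$ gives an upper bound for $|t|$.
\end{lemma}

\begin{proof}
We may assume that $x$ lies in a fixed compact set. The first two statements are read off in product charts of $P$, since a leaf meets such a chart in at most one plaque by \ref{A2}. The others follow from \ref{A1}.
\end{proof}

\begin{lemma}
\label{lem:fellow}
There is $\eps_1\in(0,\eps_0]$ with the following property. Let $y=\phi^tx$ and $y'=\phi^{t'}x'$, where $t\geq0$ and $d(x,x'),d(y,y')\leq\eta\leq\eps_1$. Let $\delta>0$.
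\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $T=T(\delta)$ such that $d(\phi^rx,p(x'))<\delta$ for $T\leq r\leq t-T$.
\item If $\eta$ is small enough in terms of $\delta$, then for every $r\in[0,t]$ there is $r'$ with
$$
    d(\phi^rx,\phi^{r'}x')<\delta,\quad
    |r'-r|\leq\delta(r+1),\quad
    |(t'-r')-(t-r)|\leq\delta(t-r+1).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=p(x)$ and $q'=p(x')$. If $\eps_1$ is small, then $q_1=[q',q]$ passes within $\eps_0$ of $y$ and $q_2=[q,q']$ passes within $\eps_0$ of $x$. By \ref{A3}, both are as close as we wish to $\phi^rx$ when $r$ and $t-r$ are large. Since $q'=[q_1,q_2]$, Lemma~\ref{lem:uniform}(i) gives (a).

By (a) and the uniform continuity of the flow for bounded times, the whole segment from $x$ to $y$ is as close as we wish to $q'$ when $\eta$ is small. Divide $[0,r]$ into at most $r+1$ intervals of length at most one, and $[r,t]$ into at most $t-r+1$ such intervals. For each division point choose a nearby point of $q'$, starting with $x'$ and ending with $y'$. By Lemma~\ref{lem:uniform}(iii), the time between consecutive chosen points differs by less than $\delta$ from the length of the corresponding interval. Summing gives (b).
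\end{proof}

We record two consequences. By (a), two orbits that stay within $\eps_1$ of each other for all time coincide. Also,
\begin{equation}
\label{eqn:leaf}
    q\subseteq W^u(x)
    \quad\Longleftrightarrow\quad
    d(\phi^{-t}x,q)\to0\ \text{ as }t\to\infty,
\end{equation}
and similarly for stable leaves. Indeed, (b) shows that the condition on the right is transitive, so ``$\Longrightarrow$'' follows from \ref{A3} along a finite chain of nearby orbits. Conversely, under that condition $[q,p(x)]$ passes near $\phi^{-t}x$ for large $t$, and so does $[p(x),q]$. The latter orbit lies in the stable leaf of $p(x)$, so it equals $p(x)$ by \ref{A3}. Hence $q\subseteq W^u(x)$.

By \eqref{eqn:leaf}, a self orbit equivalence $g$ preserves each foliation if $\sgn(g)=1$ and exchanges them otherwise. Moreover, $\pi$ acts faithfully on $P$. If $a\neq1$ acted trivially, the points $a^nx$, for $n\in\mathbb Z$, would run off to both ends of $p(x)$ while keeping a constant distance from every other orbit. This contradicts \ref{A3}.

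\subsection{Realization by homeomorphisms}

\begin{prop}
\label{prop:top}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every finite subgroup $G\subseteq\Sym(\phi)$ lifts isomorphically to a group of self orbit equivalences.
\item If $G$ is a finite group of self orbit equivalences, then $\phi$ can be reparametrized so that $g\phi^t=\phi^{\sgn(g)t}g$ for all $g\in G$.
\end{enumerate}
\end{prop}

\begin{proof}
For $x,y$ on one orbit in $X$, let $t(x,y)$ be the signed time from $x$ to $y$.

(a) Suppose that a lift to $X$ of a self orbit equivalence acts trivially on $P$. It normalizes $\pi$, and so commutes with $\pi$ by faithfulness. Hence it is the lift of a time shift. Now let $\Gamma$ be the group of homeomorphisms of $P$ induced by all lifts of all representatives of elements of $G$. By the preceding remark, $\Gamma/\pi\cong G$.

For each $\gamma\in\Gamma$ choose such a lift $h_\gamma$ inducing $\gamma$, in such a way that $h_{a\gamma}=ah_\gamma$ for $a\in\pi$. Then also $h_{\gamma a}=h_\gamma a$, because $h_\gamma ah_\gamma^{-1}$ is the deck transformation $\gamma a\gamma^{-1}$. For $\alpha\in\Gamma$ and points $x,y$ with $p(y)=\alpha p(x)$, put
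$$
    \Phi_\alpha(x,y)=\sum_{\gamma\in\pi\backslash\Gamma}
    \sgn(\gamma)\,t(h_{\gamma\alpha}x,h_\gamma y).
$$
As a function of $y$, this is an increasing homeomorphism from the orbit $\alpha p(x)$ to $\bR$. Define $\alpha\cdot x$ to be its zero, which depends continuously on $x$. Additivity of $t$ gives
$$
    \Phi_{\alpha'\alpha}(x,z)=\sgn(\alpha')\,\Phi_\alpha(x,y)+\Phi_{\alpha'}(y,z).
$$
Hence $\alpha'\cdot(\alpha\cdot x)=(\alpha'\alpha)\cdot x$. For $a\in\pi$, the relation $h_{\gamma a}=h_\gamma a$ gives $a\cdot x=ax$. We have thus lifted the action of $\Gamma$ on $P$ to an action on $X$ extending that of $\pi$. It descends to the required action of $G$.

(b) Let $\Gamma$ be the group of all lifts of elements of $G$. Declare the new time from $x$ to $y$ to be $\sum_{\gamma\in\pi\backslash\Gamma}\sgn(\gamma)\,t(\gamma x,\gamma y)$.
\end{proof}

From now on, $G$ is a finite group of self orbit equivalences and $\phi$ is parametrized as in (b). Let $\Gamma$ be the group of lifts of elements of $G$, and let $\Gamma_0$ be the kernel of $\sgn$ on $\Gamma$. Both groups act properly and cocompactly on $X$. Replacing $d(x,y)$ by $\max_{\gamma\in\pi\backslash\Gamma}d(\gamma x,\gamma y)$, we assume that $d$ is $\Gamma$-invariant.

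\section{Regular potentials}
\label{sec:potentials}

This section provides a substitute for H\"older functions. A \emph{potential} is a continuous $\Gamma_0$-invariant function $f\colon X\to[0,\infty)$. For $y=\phi^tx$ we write $\int_x^yf=\int_0^tf(\phi^rx)\,dr$, and we put
$$
    \omega_f(\eta)=\sup\Bigl\{\,\Bigl|\int_x^yf-\int_{x'}^{y'}f\Bigr|\ :\ d(x,x')\leq\eta,\ d(y,y')\leq\eta\Bigr\}.
$$
The supremum is over orbit segments of all lengths. We call $f$ \emph{regular} if $\omega_f(\eta)\to0$ as $\eta\to0$. Since the time parameter is merely continuous, constant functions need not be regular.

Nonnegative linear combinations of regular potentials are regular. If $f$ is regular, then $\omega_f(\eps_1)<\infty$. Indeed, by Lemmas~\ref{lem:fellow}(a) and \ref{lem:uniform}, two long segments with $\eps_1$-close endpoints have endpoints as close as we wish after pieces of bounded duration are removed.

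\subsection{A metric on transversals}

Let $D\subseteq P$ be a compact disk. For $q\in D$, let $z(q)$ be the point of $q$ with $\theta=0$. For $n>0$, let $V_n$ be the set of pairs $(q,q')\in D\times D$ such that
$$
    d(\phi^rz(q),q')<\eps_1
    \quad\text{and}\quad
    d(\phi^rz(q'),q)<\eps_1
    \qquad\text{for all }|r|\leq n.
$$

\begin{lemma}
\label{lem:frink}
There are a metric $\rho$ inducing the topology of $D$ and constants $C>0$ and $c>1$ such that $\rho\leq Cn^{-c}$ on $V_n$.
\end{lemma}

\begin{proof}
Each $V_n$ is a symmetric neighborhood of the diagonal. We claim that for every $\delta>0$ there is $T$ such that, whenever $(q,q')\in V_n$ and $|r|\leq n-T$,
\begin{equation}
\label{eqn:Vn}
    d(\phi^rz(q),\phi^{r'}z(q'))<\delta
    \quad\text{for some }r'\text{ with }|r'|\leq(1+\delta)|r|+\delta.
\end{equation}
By Lemma~\ref{lem:fellow}(a), for l  arge $T$ both $z(q)$ and $\phi^rz(q)$ are as close as we wish to $q'$. Since $\theta$ is uniformly continuous near $z(D)$, the point $z(q')$ is then close to $z(q)$. Lemma~\ref{lem:fellow}(b) now gives \eqref{eqn:Vn}. This also shows that the sets $V_n$ form a neighborhood basis of the diagonal.

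Apply \eqref{eqn:Vn} three times with $\delta=\min(\eps_1/3,1/10)$. We obtain $n_0$ such that
$$
    V_{3n/2}\circ V_{3n/2}\circ V_{3n/2}\subseteq V_n
    \qquad\text{for }n\geq n_0.
$$
Put $U_0=D\times D$ and $U_k=V_{n_0(3/2)^k}$ for $k\geq1$. Frink's lemma \cite[Chapter~6, Lemma~12]{Kel} says that symmetric relations containing the diagonal, with $U_0=D\times D$ and $U_{k+1}\circ U_{k+1}\circ U_{k+1}\subseteq U_k$, are a basis for the uniformity of a pseudometric that is $O(2^{-k})$ on $U_k$. The lemma follows with $c=\log2/\log(3/2)$.
\end{proof}

\subsection{Existence of regular potentials}

\begin{prop}
\label{prop:regular}
Let $A,B\subseteq X$ be disjoint closed $\Gamma_0$-invariant sets. Then there is a regular potential that is at least $1$ on $A$ and vanishes on $B$.
\end{prop}

\begin{proof}
By cocompactness, it suffices to find one that vanishes on $B$ and is positive at a given $x_0\in A$. Choose a disk $D$ with $p(x_0)$ in its interior, and set
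$$
    F(x)=b(p(x))\,\kappa(\theta(x)),\qquad f=\sum_{\gamma\in\Gamma_0}F\circ\gamma.
$$
Here $b\geq0$ is $\rho$-Lipschitz and supported in the interior of $D$, and $\kappa\geq0$ is continuous with compact support and integral one. We choose them so that $F(x_0)>0$ and $F$ vanishes on $B$. Take $\delta_0>0$ so small that the closed $2\delta_0$-neighborhood of $\supp F$ projects into $D$. Let $K$ be the closed $\delta_0$-neighborhood of $\supp F$.

Fix a large $n$. Consider segments from $x$ to $y=\phi^tx$ and from $x'$ to $y'=\phi^{t'}x'$, on orbits $q$ and $q'$, with $t\geq0$ and $\eta$-close endpoints. If $t\leq4n$, the difference of the integrals tends to zero with $\eta$, by uniform continuity. Suppose that $t>4n$, and let
$$
    S=\{\gamma\in\Gamma_0:\gamma\phi^rx\in K\text{ for some }r\in[n,t-n]\}.
$$

For $\gamma\in S$, choose such an $r$ and put $n_\gamma=\min(r,t-r)\geq n$. The function $\theta$ is bounded on the $\delta_0$-neighborhood of $K$. Hence, if $n$ is large and $\eta$ is small, Lemma~\ref{lem:fellow}(b) applied to each of the two segments shows the following:
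\begin{itemize}
\item each segment contains the entire part of its orbit on which $F\circ\gamma\neq0$;
\item $(\gamma q,\gamma q')\in V_{n_\gamma/2}$.
\end{itemize}
The two integrals of $F\circ\gamma$ therefore differ by $|b(\gamma q)-b(\gamma q')|=O(n_\gamma^{-c})$. Each unit interval of values of $r$ accounts for a bounded number of elements of $S$. Thus the total contribution of $S$ is $O(n^{1-c})$.

For $\gamma\notin S$, the function $F\circ\gamma$ vanishes on the $\delta_0$-neighborhood of $\phi^{[n,t-n]}x$. By Lemma~\ref{lem:fellow}(b), this neighborhood contains $\phi^{[n,t'-n]}x'$ when $\eta$ is small in terms of $n$. The remaining contribution is then at most
$$
    \sum_{\gamma\in\Gamma_0}\int_0^n
    \Bigl(|F(\gamma\phi^rx)-F(\gamma\phi^rx')|+|F(\gamma\phi^{-r}y)-F(\gamma\phi^{-r}y')|\Bigr)\,dr,
$$
which tends to zero uniformly as $\eta\to0$. We conclude that $\limsup_{\eta\to0}\omega_f(\eta)=O(n^{1-c})$ for every large $n$, so $f$ is regular.
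\end{proof}

\section{Measures on unstable leaves}
\label{sec:measures}

In this section, we attach a family of measures to a positive regular potential and control its behavior under stable holonomy. We then choose the potential so that every nonempty bounded open interval has finite positive measure.

\subsection{Construction and holonomy}
\label{subsec:construction}

Let $f$ be a positive regular potential, and write $\omega=\omega_f$. For $y\in W^u(x)$, use \eqref{eqn:leaf} to choose $x_n\in p(x)$ and $y_n\in p(y)$ tending to the negative ends of these orbits, with $d(x_n,y_n)\to0$. By regularity, the limit
$$
    \beta(x,y)=\lim_{n\to\infty}\Bigl(\int_{y_n}^yf-\int_{x_n}^xf\Bigr)
$$
exists and does not depend on the choices. It is $\Gamma_0$-invariant and satisfies
$$
    \beta(x,z)=\beta(x,y)+\beta(y,z),\qquad
    \beta(x,\phi^tx)=\int_x^{\phi^tx}f,\qquad
    |\beta(x,y)|\leq\omega(d(x,y)).
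$$
Flowing both points backward until they are close shows that $\beta$ is continuous on the space of pairs lying in a common unstable leaf.

Fix $\eps=\eps_1/4$. For $0<r\leq2\eps$, let $J_r(x)$ be the connected component containing $p(x)$ of
$$
    \{q\in p(W^u(x)):d(x,q)<r\}.
$$
It is a bounded open interval in an unstable leaf of $P$. We abbreviate $J(x)=J_\eps(x)$. By \ref{A3}, for every $\delta>0$ we have
\begin{equation}
\label{eqn:contract}
    J_{2\eps}(\phi^tx)\subseteq J_\delta(x)
    \qquad\text{for all $x$ and all }t\geq T(\delta).
\end{equation}
In particular, every nonempty open interval in an unstable leaf contains some $J(y)$.

\begin{lemma}
\label{lem:shrink}
For every $\delta\in(0,2\eps]$ there is $T$ such that the following holds. If $y\in W^u(z)$, $\beta(z,y)\geq T$ and $p(z)\in J_{2\eps}(y)$, then $J_{2\eps}(y)\subseteq J_\delta(z)$.
\end{lemma}

\begin{proof}
Choose $w=\phi^tz$ within $2\eps$ of $y$. Then $\beta(z,w)\geq T-\omega(2\eps)$, so $t$ is large. Each orbit in $J_{2\eps}(y)$ passes within $4\eps\leq\eps_0$ of $w$, and hence within $\delta$ of $z$.
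\end{proof}

For $r\in[\eps,2\eps]$ and a bounded set $E\subseteq p(W^u(x))$, define
$$
    \mu_x^r(E)=\lim_{T\to\infty}\ \inf\Bigl\{\sum_je^{-\beta(x,y_j)}:\
    y_j\in W^u(x),\ \beta(x,y_j)\geq T,\ E\subseteq\bigcup_jJ_r(y_j)\Bigr\},
$$
where the covers are finite or countable. By Lemma~\ref{lem:shrink}, the covering intervals that meet a given compact interval become uniformly small as $T\to\infty$. Carath\'eodory's criterion then shows that $\mu_x^r$ defines a Borel measure. Covering a point $p(z)$ by $J_r(\phi^tz)$ with $t\to\infty$ shows that it has no atoms.

These measures increase as $r$ decreases, and we set
$$
    \mu_x=\lim_{r\downarrow\eps}\mu_x^r.
$$
This limit will absorb small changes of radius caused by holonomy. The family $(\mu_x)$ is $\Gamma_0$-equivariant. By the definition and \eqref{eqn:contract}, there is a constant $C$ with
\begin{equation}
\label{eqn:scaling}
    \mu_y=e^{\beta(x,y)}\mu_x\quad\text{for }y\in W^u(x),
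    \qquad
    \mu_x\leq\mu_x^\eps\leq C\mu_x^{2\eps}\leq C\mu_x.
\end{equation}

For nearby points $x,x'$, consider the stable holonomy $H(q)=[q,p(x')]$ from the unstable leaf of $p(x)$ to that of $p(x')$. By Lemma~\ref{lem:uniform}, there are $\delta_1>0$ and a nondecreasing function $\delta\mapsto\delta'$ on $(0,\delta_1]$, with $2\delta\leq\delta'\leq\eps$ and $\delta'\to0$ as $\delta\to0$, such that
$$
    d(x,x')<\delta\quad\Longrightarrow\quad
    H\text{ is defined on }J_{2\delta}(x)\text{ and maps it into }J_{\delta'}(x').
$$
Fix $\delta_2>0$ with $\delta_2'\leq\delta_1$. None of these choices depends on $f$.

\begin{lemma}
\label{lem:transfer}
Let $\delta\in(0,\delta_1]$ and $\eta>0$. There is $T$ with the following property. Suppose that $d(x,x')<\delta$, that $y\in W^u(x)$ satisfies $\beta(x,y)\geq T$, and that $J_r(y)$ meets $J_\delta(x)$, where $r+\eta\leq2\eps$. Then $J_r(y)\subseteq J_{2\delta}(x)$, and there is $y'\in W^u(x')$ with
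$$
    H(J_r(y))\subseteq J_{r+\eta}(y'),\qquad
    |\beta(x',y')-\beta(x,y)|\leq3\omega(3\delta').
$$
\end{lemma}

\begin{proof}
We may assume that $\eta\leq\delta'$. The first inclusion follows from Lemma~\ref{lem:shrink}. For $q\in J_r(y)$, choose $z,w\in q$ with $d(z,x)<2\delta$ and $d(w,y)<r$. The orbit $H(q)$ lies in the stable leaf of $q$ and passes within $3\delta'\leq\eps_0$ of $z$. If $T$ is large, then $w$ lies far in the future of $z$, so $d(w,H(q))<\eta/2$ by \ref{A3}.

Taking $q=p(y)$ and $w=y$, we find $y'\in H(p(y))$ within $\eta/2$ of $y$. Every orbit in the interval $H(J_r(y))$ then passes within $r+\eta$ of $y'$, which gives the second inclusion.

Finally, choose $z\in p(y)$ within $2\delta$ of $x$ and $z'\in p(y')$ within $\delta'$ of $x'$. The estimate follows from
$$
    \beta(x,y)=\beta(x,z)+\int_z^yf,\qquad
    \beta(x',y')=\beta(x',z')+\int_{z'}^{y'}f.\qedhere
$$
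\end{proof}

\begin{cor}
\label{cor:holonomy}
There is a finite function $\Omega$ on $(0,\delta_2]$, with $\Omega(\delta)\to0$ as $\delta\to0$, such that for $d(x,x')<\delta$ and every Borel set $E\subseteq J_\delta(x)$,
$$
    e^{-\Omega(\delta)}\mu_x(E)\leq\mu_{x'}(H(E))\leq e^{\Omega(\delta)}\mu_x(E).
$$
\end{cor}

\begin{proof}
For $\delta\leq\delta_1$ and $\eps<r<r+\eta\leq2\eps$, Lemma~\ref{lem:transfer} transports covers and gives
$$
    \mu_{x'}^{r+\eta}(H(E))\leq e^{3\omega(3\delta')}\mu_x^r(E)\leq e^{3\omega(3\delta')}\mu_x(E).
$$
Letting $r+\eta$ decrease to $\eps$ proves the upper bound. For the lower bound, apply the upper bound to $H^{-1}$, with $\delta'$ in place of $\delta$.
\end{proof}

\subsection{Growth rates on attractors}

An \emph{attractor} is a minimal nonempty closed $\Gamma_0$-invariant subset of $X$ that is a union of weak unstable leaves. By cocompactness and Zorn's lemma, every nonempty closed $\Gamma_0$-invariant union of such leaves contains an attractor.

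Suppose that two attractors contain nearby points $x$ and $x'$. The orbit $[p(x'),p(x)]$ lies in the first and is forward asymptotic to the second. The two attractors therefore intersect, and so coincide. Hence there are only finitely many attractors $\Lambda_1,\dots,\Lambda_k$, at positive distances from one another. Let $\Lambda$ be their union.

We keep the positive regular potential $f$ of Section~\ref{subsec:construction}.

\begin{lemma}
\label{lem:dense}
Let $\delta>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $y\in X$, there is $w\in W^u(y)$ with $J(w)\subseteq J(y)$ and $d(w,\Lambda)<\delta$.
\item There is $R$ such that, for all $y,z$ in the same attractor, there is $w\in W^u(y)$ with
$$
    J(w)\subseteq J(y),\qquad 0\leq\beta(y,w)\leq R,\qquad d(w,\Gamma_0z)<\delta.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $y$. For $r<\eps/2$, let $Z_r$ be the set of limits of sequences $\gamma_nw_n$, where
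$$
    \gamma_n\in\Gamma_0,\qquad p(w_n)\in J_r(y),\qquad \beta(y,w_n)\to\infty.
$$
The union $Z$ of these sets is nonempty and $\Gamma_0$-invariant. We claim that it is a union of weak unstable leaves.

Let $v=\lim\gamma_nw_n\in Z_r$, and let $v'\in W^u(v)$ satisfy $d(v,v')<\eta$, where $\eta$ is given by Lemma~\ref{lem:uniform} for the constant $\eps$. There are $w_n'\in W^u(y)$ with $\gamma_nw_n'\to v'$. Fix $r'\in(r,\eps/2)$. For large $n$, Lemmas~\ref{lem:uniform}(ii) and \ref{lem:shrink} give $p(w_n')\in J(w_n)\subseteq J_{r'}(y)$. Also $\beta(y,w_n')\to\infty$, so $v'\in Z_{r'}$. Since leaves are connected, the claim follows.

Thus $\overline Z$ contains an attractor, and equals $\Lambda_i$ if $y\in\Lambda_i$. For $z\in\overline Z$ and any $T>0$, we can find $w$ with
$$
    p(w)\in J_{\eps/2}(y),\qquad \beta(y,w)>T,\qquad d(w,\Gamma_0z)<\delta.
$$
By Lemma~\ref{lem:shrink}, for a suitable $T$ independent of $y$, these conditions imply $J(w)\subseteq J(y)$. This proves (a). If $y$ and $z$ are perturbed slightly, the three conditions still hold for a point near $w$. The bound $R$ in (b) now follows from the compactness of $(\Lambda_i/\Gamma_0)^2$.
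\end{proof}

Fix an attractor $\Lambda_i$. For $y\in\Lambda_i$ and $T\geq0$, let $N(y,T)$ be the least number of intervals $J(w)$, with $w\in W^u(y)$ and $\beta(y,w)=T$, needed to cover $J(y)$. Put
$$
    \Nup(T)=\sup_{y\in\Lambda_i}N(y,T),\qquad
    \Nlo(T)=\inf_{y\in\Lambda_i}N(y,T).
$$

\begin{lemma}
\label{lem:count}
There are constants $h_i>0$ and $C\geq1$ such that, for all large $T$,
$$
    C^{-1}e^{h_iT}\leq\Nlo(T)\leq\Nup(T)\leq Ce^{h_iT}.
$$
\end{lemma}

\begin{proof}
For bounded $T$, the points $w$ with $p(w)\in J(y)$ and $\beta(y,w)=T$ lie at bounded distance from $y$. By Lemma~\ref{lem:uniform}(ii), a maximal $\eta$-separated set of such points gives a cover. Hence $\Nup$ is locally bounded. Refining covers gives $\Nup(T+T')\leq\Nup(T)\Nup(T')$, so that
$$
    h_i:=\lim_{T\to\infty}\frac{\log\Nup(T)}{T}
    \quad\text{exists, and}\quad
    \Nup(T)\geq e^{h_iT}.
$$
Lemma~\ref{lem:shrink} shows that $\Nup(T)\to\infty$.

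Next, we compare $\Nup$ with $\Nlo$. Let $y,y_1\in\Lambda_i$. By \eqref{eqn:contract}, there is a fixed $T_0$ such that $z=\phi^{-T_0}y$ satisfies $J(y)\subseteq J_{\delta_2}(z)$. After translating $y_1$ by $\Gamma_0$, Lemma~\ref{lem:dense}(b) gives $w\in W^u(y_1)$ with
$$
    J(w)\subseteq J(y_1),\qquad 0\leq\beta(y_1,w)\leq R,\qquad d(w,z)<\delta_2.
$$
Then $J(y)\subseteq H(J_{\delta_1}(w))$, where $H$ is the holonomy from the leaf of $w$ to that of $z$.

Let $c$ be a large constant. Cover $J(y_1)$ by $N(y_1,T+c)$ intervals $J(v)$ with $\beta(y_1,v)=T+c$. For each one meeting $J_{\delta_1}(w)$, Lemma~\ref{lem:transfer} gives $v'\in W^u(y)$ with
$$
    H(J(v))\subseteq J_{2\eps}(v'),\qquad \beta(y,v')\geq T+c-c_0,
$$
where $c_0$ is independent of $y,y_1,T$ and $c$. Let $v''\in p(v')$ satisfy $\beta(y,v'')=T$. If $c$ is large enough, then $J_{2\eps}(v')\subseteq J(v'')$ by \eqref{eqn:contract}. Therefore $N(y,T)\leq N(y_1,T+c)\leq\Nup(c)N(y_1,T)$, and
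\begin{equation}
\label{eqn:compare}
    \Nup(T)\leq\Nup(c)\,\Nlo(T).
\end{equation}

Finally, take a minimal cover of $J(y)$ at level $T$, with $n=N(y,T)$ members, and order them by left endpoint. By minimality, members whose indices differ by at least two are disjoint. All members except the first two and the last two are therefore contained in $J(y)$. We obtain at least $(n-4)/2$ disjoint intervals $J(w)\subseteq J(y)$ with $\beta(y,w)=T$.

In a minimal cover of $J(y)$ at level $T+T'$, at least $\Nlo(T')$ members meet each such $J(w)$. At most four of them contain an endpoint of $J(w)$, and the others are contained in $J(w)$. Consequently, if $\Nlo(T),\Nlo(T')\geq8$, then
$$
    \Nlo(T+T')\geq\tfrac12\bigl(\Nlo(T)-4\bigr)\bigl(\Nlo(T')-4\bigr)\geq\tfrac18\,\Nlo(T)\,\Nlo(T').
$$
By \eqref{eqn:compare}, we have $\Nlo(T)\to\infty$. For large $T$, iteration gives $(\Nlo(T)/8)^j\leq\Nup(jT)$ for all $j$, so $\Nlo(T)\leq8e^{h_iT}$. In particular $h_i>0$. Together with \eqref{eqn:compare}, this proves the lemma.
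\end{proof}

\begin{cor}
\label{cor:attractor}
Let $\tilde f$ be a positive regular potential equal to $h_if$ on $\Lambda_i$, and let $(\tilde\mu_x)$ be its family of measures. Then $\tilde\mu_y(J(y))$ is bounded away from $0$ and $\infty$ for $y\in\Lambda_i$.
\end{cor}

\begin{proof}
By \eqref{eqn:scaling}, it suffices to estimate $\tilde\mu_y^\eps$. On leaves in $\Lambda_i$, the weights defining this measure are $e^{-h_i\beta}$. Covers at level $T$ give the upper bound $\Nup(T)e^{-h_iT}\leq C$.

Conversely, take a cover of the compact interval $\overline{J(y)}$ by intervals $J(y_j)$, with all $T_j=\beta(y,y_j)$ large. We may assume that it is finite. For $T$ much larger than every $T_j$,
$$
    C^{-1}e^{h_iT}\leq N(y,T)\leq\sum_j\Nup(T-T_j)\leq Ce^{h_iT}\sum_je^{-h_iT_j}.
$$
Thus $\tilde\mu_y^\eps(\overline{J(y)})\geq C^{-2}$, and the endpoints have measure zero.
\end{proof}

\subsection{The choice of potential}

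\begin{prop}
\label{prop:potential}
There is a positive regular potential for which every $\mu_x$ is finite on compact intervals and positive on nonempty open intervals.
\end{prop}

\begin{proof}
Choose $\delta_3\in(0,\delta_2]$ such that the open $\delta_3$-neighborhoods $U_i$ of the attractors have disjoint closures. Let $U$ be their union. By Proposition~\ref{prop:regular}, there are regular potentials $f_0,\dots,f_k$ such that
\begin{itemize}
\item $f_0\geq1$ outside $U$, and $f_0=0$ on $\Lambda$;
\item for $i\geq1$, we have $f_i\geq1$ on $U_i$, and $f_i=0$ on $\Lambda_j$ for $j\neq i$.
\end{itemize}
Let $h_1,\dots,h_k$ be given by Lemma~\ref{lem:count} for the positive potential $f_0+\dots+f_k$.

Choose a locally finite $\Gamma_0$-invariant cover $\mathcal Q$ of $X$ by sets of diameter less than $\eta$, where $\eta$ is given by Lemma~\ref{lem:uniform} for the constant $\delta_2$. Thus $p(w')\in J_{\delta_2}(w)$ whenever $w,w'$ lie in one member of $\mathcal Q$ and in one weak unstable leaf. There is $L$ such that $\phi^{[0,1]}Q$ meets at most $L$ members of $\mathcal Q$, for every $Q\in\mathcal Q$. Fix $K>\log L$, and put
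$$
    f=Kf_0+h_1f_1+\dots+h_kf_k.
$$
From now on, $\beta$ and $\mu$ refer to this potential. Corollary~\ref{cor:attractor} applies to it on every attractor. Together with \eqref{eqn:scaling}, it shows that every nonempty open interval in a leaf of $\Lambda$ has positive measure. Corollary~\ref{cor:holonomy} then gives a constant $C_1$ with
\begin{equation}
\label{eqn:near}
    0<\mu_w(J_{\delta_2}(w))\leq C_1\qquad\text{for all }w\in U.
\end{equation}
By Lemma~\ref{lem:dense}(a), every nonempty open interval in an unstable leaf contains $J(w)$ for some $w\in U$. This proves positivity.

To prove finiteness, let $A\subseteq p(W^u(x))$ be a compact interval. For $q\in A$, let $z(q)\in q$ be the point with $\beta(x,z(q))=0$, and put
$$
    A_n=\{q\in A:\phi^tz(q)\notin U\text{ for }0\leq t\leq n\}.
$$
The set $\phi^{[n,n+1]}z(A)$ meets at most $C_2L^n$ members of $\mathcal Q$. If $q\in A_n$ and $t\geq n$, then $\beta(x,\phi^tz(q))\geq Kn$.

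Each $q\in A_n\setminus A_{n+1}$ has a point $\phi^tz(q)\in U$ with $t\in[n,n+1]$. Select one such point $w$ in each member of $\mathcal Q$ that contains one. The intervals $J_{\delta_2}(w)$ cover $A_n\setminus A_{n+1}$, so \eqref{eqn:scaling} and \eqref{eqn:near} give
$$
    \mu_x(A_n\setminus A_{n+1})\leq C_1C_2L^ne^{-Kn}.
$$
These bounds are summable. The same reasoning shows that $\mu_x(A\setminus A_0)<\infty$.

Lastly, for each $n$ the set $\bigcap_jA_j$ is covered by at most $C_2L^n$ intervals $J(w)$ with $\beta(x,w)\geq Kn$. It has measure zero by the definition of $\mu_x^\eps$. Hence $\mu_x(A)<\infty$.
\end{proof}

\section{The smooth realization problem}
\label{sec:smooth}

We now use the measures as coordinates. This yields a $C^1$ model of the flow and the group action, which we then approximate by a smooth one.

\subsection{An invariant structure on the orbit space}

\begin{thm}
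\label{thm:C1}
The plane $P$ has a $\Gamma$-invariant $C^1$ structure, with charts in which the two foliations are horizontal and vertical. Moreover, there are $c>0$ and a continuous $\Gamma$-invariant family of norms $\|\cdot\|_x$ on $T_{p(x)}P$, for $x\in X$, such that for $t\geq0$,
$$
    \|v^u\|_{\phi^tx}\geq e^{ct}\|v^u\|_x,\qquad
    \|v^s\|_{\phi^tx}\leq e^{-ct}\|v^s\|_x
$$
whenever $v^u$ and $v^s$ are tangent to the unstable and stable leaves, respectively.
\end{thm}

\begin{proof}
Take $f$ from Proposition~\ref{prop:potential}. Each $\mu_x$ is locally finite, has no atoms and has full support. Its distribution function is therefore a coordinate on $p(W^u(x))$. Changing $x$ within the leaf changes this coordinate by an affine map.

We show that stable holonomies are $C^1$ in these coordinates. Let $x,x'$ lie in one weak stable leaf, and let $H$ be the holonomy between their unstable leaves, defined near $p(x)$. Choose $x_n\in p(x)$, $x_n'\in p(x')$ and $\eta_n\to0$ with $d(x_n,x_n')<\eta_n$. By \eqref{eqn:scaling} and Corollary~\ref{cor:holonomy}, every nondegenerate interval $E\subseteq J_{\eta_n}(x_n)$ satisfies
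$$
    \Bigl|\log\frac{\mu_{x'}(H(E))}{\mu_x(E)}-\int_x^{x_n}f+\int_{x'}^{x_n'}f\Bigr|\leq\Omega(\eta_n).
$$
Each $J_{\eta_n}(x_n)$ is a neighborhood of $p(x)$ in its leaf, and $\Omega(\eta_n)\to0$. Hence the difference quotients of $H$ have a finite nonzero limit as both arguments tend to $p(x)$. This holds at every point of the domain, so $H$ is $C^1$ with nonzero derivative.

We also need measures on stable leaves. If $\Gamma=\Gamma_0$, we obtain them by applying the same construction to the reversed flow. Otherwise, pick $\gamma_1\in\Gamma\setminus\Gamma_0$ and define the stable measure at $x$ to be $(\gamma_1^{-1})_*\mu_{\gamma_1x}$. This does not depend on $\gamma_1$. In both cases, $\Gamma_0$ preserves each family of measures and $\Gamma\setminus\Gamma_0$ exchanges the two families.

Near $q_0\in P$, use as a chart the coordinates of $[q,q_0]$ and $[q_0,q]$ in the two leaves through $q_0$. The transition maps are products of holonomies, so they are $C^1$. The group $\Gamma$ preserves this atlas up to exchanging the two coordinates.

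Let $\|\cdot\|_x$ be the Euclidean norm for which the two leaves are orthogonal and have the two measures at $x$ as length elements. It is continuous in $x$ by Corollary~\ref{cor:holonomy}. The required inequalities follow from \eqref{eqn:scaling}, since the potentials are bounded below by a positive constant.
\end{proof}

\begin{lemma}
\label{lem:C1model}
There are a $C^1$ structure on $M$ and a reparametrization $\psi$ of $\phi$ such that $G$ acts by $C^1$ diffeomorphisms, $\psi\colon\bR\times M\to M$ is $C^1$, the map $p\colon X\to P$ is a $C^1$ submersion, and $g\psi^t=\psi^{\sgn(g)t}g$.
\end{lemma}

\begin{proof}
Choose compactly supported functions $b\geq0$ on $P$ and $\kappa\geq0$ on $\bR$, where $b$ is $C^1$ and $\kappa$ is continuous with integral one. We require $F=(b\circ p)(\kappa\circ\theta)$ to be positive on a compact set meeting every $\Gamma$-orbit. Suppose that $\supp\kappa\subseteq[-R,R]$, and let
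$$
    B=p^{-1}(\supp b)\cap\theta^{-1}[-R,R].
$$
Given $x_0\in X$, let $S\subseteq\Gamma$ be a finite set containing every $\gamma$ with $\gamma x_0\in B$. Put
$$
    \sigma_S(x)=\sum_{\gamma\in S}\int_{-\infty}^0F(\gamma\phi^tx)\,dt.
$$
Near $x_0$, the derivative of $\sigma_S$ along the flow is the positive $\Gamma$-invariant function $\sum_{\gamma\in\Gamma}F\circ\gamma$. Hence $(p,\sigma_S)$ is a local homeomorphism to $P\times\bR$ near $x_0$.

If $\gamma x_0\notin B$, then adding $\gamma$ to $S$ changes $\sigma_S$ near $x_0$ either by $0$ or by $b(\gamma p(x))$. This is a $C^1$ function of $p(x)$. The maps $(p,\sigma_S)$ therefore define a $C^1$ structure on $X$. For $\alpha\in\Gamma$, we have
$$
    \sigma_S(\alpha x)=
    \begin{cases}
    \sigma_{S\alpha}(x)&\text{if }\sgn(\alpha)=1,\\[2pt]
    \sum_{\gamma\in S}b(\gamma\alpha p(x))-\sigma_{S\alpha}(x)&\text{if }\sgn(\alpha)=-1.
    \end{cases}
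$$
Thus $\Gamma$ acts by $C^1$ diffeomorphisms. Let $\psi$ be the flow given in these charts by translation of the coordinate $\sigma_S$. The structure and the flow descend to $M$.
\end{proof}

\subsection{Proofs of the main theorems}

We use four standard results.
\begin{itemize}
\item A $C^1$ action of a finite group on a closed $C^1$ manifold is smooth for some compatible $C^\infty$ structure \cite{Pal}.
\item A closed smooth $G$-manifold embeds equivariantly in an orthogonal representation of $G$ \cite{Mos}.
\item A nonsingular $C^1$ vector field on a closed manifold is Anosov if the induced linear flow on the normal bundle of its orbits is hyperbolic \cite{Doe}.
\item A vector field $C^1$-close to an Anosov field is Anosov, and the two flows are related by a direction-preserving orbit equivalence $C^0$-close to the identity \cite{KH}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{main:smoothing}]
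By Proposition~\ref{prop:top}(b), the preceding sections apply to $G$. Take the $C^1$ structure and the flow $\psi$ of Lemma~\ref{lem:C1model}. Choose a compatible smooth structure in which $G$ acts smoothly. The normal bundle of the orbits lifts to $p^*TP$, so the linear flow on it is hyperbolic by Theorem~\ref{thm:C1}.

The generator of $\psi$ may be only continuous. We improve it by an equivariant form of Hart's argument \cite{Har}. Regard $M$ as an invariant submanifold of an orthogonal representation, and let $\Pi$ be the nearest-point projection from a tubular neighborhood onto $M$. Let $\chi$ be an even smooth probability density on $\bR$ supported near $0$, and put
$$
    \iota(x)=\int_\bR\psi^t(x)\,\chi(t)\,dt,\qquad u=\Pi\circ\iota.
$$
If the support is small, then $u$ is $C^1$-close to the identity and so is a $C^1$ diffeomorphism. It is $G$-equivariant because $\chi$ is even. The generator $Y_0$ of $u\psi^tu^{-1}$ satisfies
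$$
    Y_0(u(x))=-D\Pi_{\iota(x)}\Bigl(\int_\bR\psi^t(x)\,\chi'(t)\,dt\Bigr).
$$
The right-hand side is $C^1$ in $x$. Thus $Y_0$ is a nonsingular $C^1$ vector field whose linear flow on the normal bundle is hyperbolic. It is therefore Anosov, and it satisfies $g_*Y_0=\sgn(g)Y_0$.

Approximate $Y_0$ in the $C^1$ topology by a smooth field $Y_1$, and set
$$
    Y=\frac1{|G|}\sum_{g\in G}\sgn(g)\,g_*Y_1.
$$
This field is smooth, is $C^1$-close to $Y_0$, and satisfies $g_*Y=\sgn(g)Y$. By structural stability, it is Anosov, and there is an orbit equivalence from $Y$ to $Y_0$ close to the identity. Let $\ell\colon X\to X$ be its lift that is close to the identity.

It remains to make $\ell$ equivariant. The maps $\gamma^{-1}\ell\gamma$, for $\gamma\in\pi\backslash\Gamma$, send a given orbit of $Y$ to orbits of $Y_0$ that stay uniformly close to one another. These orbits coincide by Lemma~\ref{lem:fellow}(a). The time parameter makes each orbit of $Y_0$ an affine line, and $\Gamma$ acts by affine maps between these lines. Define $\bar\ell(x)$ to be the barycenter of the points $\gamma^{-1}\ell\gamma(x)$ on their common orbit.

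The map $\bar\ell$ is continuous and $\Gamma$-equivariant. It induces the same homeomorphism of orbit spaces as $\ell$, and it is an increasing bijection on each orbit. Hence it is a homeomorphism. It descends to $M$, where $\bar\ell^{-1}\circ u$ is a $G$-equivariant orbit equivalence from $\phi$ to the flow of $Y$. This map has a lift commuting with $\pi$, and $X\cong\bR^3$, so it is homotopic to the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:nielsen} and Corollary~\ref{cor:smoothing}]
Lift $G$ to a group of self orbit equivalences by Proposition~\ref{prop:top}(a), and apply Theorem~\ref{main:smoothing} to the lift. The corollary is the case of the trivial group.
\end{proof}

\end{document}
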